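\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\MD}{\mathcal D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Hb}{\overline H}

\begin{document}

\title[Correctors for nonconvex Hamilton-Jacobi equations]{Exact correctors and error estimates for the stochastic homogenization of nonconvex viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cell problem for a class of nonconvex viscous Hamilton-Jacobi equations in Gaussian environments of finite range has an exact solution for every slope in the ballistic regime, in every dimension. The corrector has a stationary gradient, and its oscillation on a ball of radius $R$ is at most of order $R^{1/2}$, with Gaussian tails and no logarithmic loss. In the plane this is the growth predicted by Kardar-Parisi-Zhang theory. It follows that the approximate cell problem and the solutions with affine data homogenize with rate exponent $\frac12$.

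The proof uses neither convexity nor subadditivity. Translation invariance gives an integration by parts formula whose kernel is a $2\times2$ minor of the Green function of the linearized equation. We prove that such minors have bounded mass near the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the viscous Hamilton-Jacobi equation
\begin{equation}\label{HJ}
u^\ep_t-\ep\Delta u^\ep+H\Big(Du^\ep,\frac x\ep\Big)=0\quad\text{in }\Rd\times(0,\infty),\qquad d\ge2,
\end{equation}
where $H=H(p,y)$ is a stationary random field which need not be convex in $p$. In periodic media the limit $\ep\to0$ is understood through the \emph{cell problem}
\begin{equation}\label{cell}
-\Delta w+H(p+Dw,y)=\Hb(p)\quad\text{in }\Rd .
\end{equation}
Its periodic solutions identify the effective Hamiltonian $\Hb$ and drive the proof of convergence \cite{LPV,E}. In random media the right notion of \emph{corrector} is a solution of \eqref{cell} with $w(y)=o(|y|)$, and Lions and Souganidis \cite{LS1} showed, for first-order equations, that there may be none.

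The stochastic theory has therefore been built without correctors. For convex $H$ this was done in \cite{S,RT} for first-order equations and in \cite{LS2,KRV} for viscous ones. The first error estimates are due to Armstrong, Cardaliaguet and Souganidis \cite{ACS}, who used the \emph{metric problem} as a substitute. They found an algebraic rate in the \emph{ballistic regime}, where $\Hb(p)>\min\Hb$, and arbitrarily slow rates on the flat spot, which they related to the absence of correctors. It is natural to ask whether correctors exist throughout the ballistic regime, and how fast they grow.

We answer the first question, and give an upper bound for the second, when $H$ is a smooth local function of white noise and satisfies $p\cdot D_pH\ge H$. This inequality holds for superlinear, positively homogeneous, nonnegative Hamiltonians, however nonconvex their level sets are. For every $p$ with $\Hb(p)>0$ we construct a solution of \eqref{cell} with stationary gradient such that, with Gaussian tails,
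\begin{equation}\label{informal}
\sup_{B_R}|w-w(0)|\le O\big(R^{1/2}\big).
\end{equation}
The precise statements are in the next section. In $d=2$ the exponent in \eqref{informal} is the roughness exponent predicted by Kardar, Parisi and Zhang \cite{KPZ}.

The closest existence result is that of Cardaliaguet and Souganidis \cite{CS}. In general ergodic media, and assuming homogenization, they obtain correctors at the extreme points of the convex hulls of the sublevel sets of $\Hb$. They also treat homogeneous Hamiltonians with a rotation invariant law. Their argument gives no rate of growth, and does not reach the slopes at which a level set of $\Hb$ is flat or bends inward. We need no information on the shape of $\Hb$. In one dimension correctors are available by other methods; see \cite{D}.

The closest error estimates are those of Armstrong and Cardaliaguet, for convex viscous equations in \cite{AC1} and for nonconvex homogeneous ones in \cite{AC2}. Feldman and Souganidis \cite{FS} extended the latter to first-order equations with star-shaped sublevel sets. We borrow from \cite{AC2} the metric problem in a half-space, and the idea of controlling its mean by restarting it from a parallel plane. At distance $t$ from the boundary the error in \cite{AC2} is of order $t^{4/5}$. Ours is of order $t^{1/2}$ and, more importantly, the bound for an increment does not depend on the distance to the boundary. Without convexity, homogenization can fail in general ergodic media \cite{Z,FFZ,J}.

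We now describe the argument. Let $m$ solve the metric problem in a half-space. Martingale and Poincar\'e inequalities bound the variance of $m(x)-m(x')$ by the distance to the boundary, which is useless when the boundary is sent to infinity. We use stationarity instead. For a direction $\theta$ parallel to the boundary and a random variable $\Phi$,
\begin{equation}\label{ibpintro}
\E\big[\partial_\theta m(x)\,\Phi\big]=-\E\big\langle\partial_\theta\MD m(x),\MD\Phi\big\rangle,
\end{equation}
where $\MD$ is the derivative with respect to the noise. If $\Phi$ is a function of the values of $m$, the right side pairs two Green functions of the linearized equation through an \emph{antisymmetric} local kernel. One may picture two diffusions running to the boundary. They may travel together for a very long time, but antisymmetry cancels this contribution and leaves only their meeting. Proposition \ref{minor} shows that what remains is bounded by a constant. Both Green functions belong to the same linear operator, so convexity plays no part.

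Gaussian integration by parts, combined with a cancellation of this type, was used by Gu and Quastel \cite{GQ} to prove that white noise is invariant for the stochastic Burgers equation. The cancellation in determinants of transition kernels goes back to Karlin and McGregor \cite{KM}, and to Fomin \cite{Fo} for Green functions. The difficulty in a static medium is that the two diffusions have no common clock and may backtrack. We synchronize them by last exit times, which produces a monotone quantity reminiscent of Glimm's interaction potential \cite{Gl}. For diffusive bounds on the analogues of correctors in planar last-passage percolation, see \cite{BS} and the recent preprints \cite{P1,P2}.

Our hypotheses are narrower than those of \cite{ACS,AC2} in two respects: the diffusion is the Laplacian, and the medium is generated by Gaussian noise. We do not prove a lower bound matching \eqref{informal}, nor uniqueness of the corrector. We also do not reach the rate $\ep^{2/3}$ which is expected for affine data in $d=2$ \cite{AC2}.

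\subsection*{Outline of the paper}
Section \ref{MR} contains the hypotheses and the results. Section \ref{Pre} collects facts about the metric problem and its linearization. The estimate for minors is proved in Section \ref{Min} and applied to the metric problem in Section \ref{Inc}. Correctors and error estimates are obtained in Section \ref{Cor}. The appendix recalls why the metric problem has a Lipschitz solution.

\subsection*{Notation and conventions}
Constants $C,c>0$ may change from line to line. They depend only on the data $d,N,q,\Lambda,\rho$ of Section \ref{MR} and on positive upper and lower bounds for the level $\mu$, or for $\Hb(p)$. We write $B_r(y)$ for an open ball, $B_r=B_r(0)$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The sub-Gaussian norm of a random variable is
\[
\|X\|_*:=\inf\{t>0:\E\exp(X^2/t^2)\le2\}.
\]
Up to constants, $\|X\|_*\le t$ is equivalent to $\Prob[|X|>\lambda]\le C\exp(-c\lambda^2/t^2)$ for all $\lambda>0$. All solutions are classical unless we say otherwise.

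\section{Assumptions and main results}\label{MR}

\subsection{The hypotheses}
Let $W$ be an $\R^N$-valued white noise on $\Rd$, let $\rho\in C_c^\infty(B_{1/4})$, and let $\Xi:=\rho*W$. This is a smooth stationary Gaussian field. The Hamiltonian is
\begin{equation}\label{form}
H(p,y):=\int_{\Rd}F\big(p,z-y,\Xi(z)\big)\,dz,
\end{equation}
where $F=F(p,z,\xi)$ is deterministic, has locally H\"older continuous first derivatives, and vanishes for $|z|\ge\frac14$. Thus $H$ is stationary with range of dependence one. The local average in \eqref{form} makes the Lipschitz constant of $H$ in $y$ deterministic.

We assume that, for some $q\in(1,2]$ and $\Lambda\ge1$,
\begin{equation}\label{growth}
|F|+|D_zF|+|D_\xi F|+(1+|p|)|D_pF|\le\Lambda(1+|p|)^q .
\end{equation}
We also assume that, for every continuous field $\Xi$ in \eqref{form} and all $p,y\in\Rd$,
\begin{equation}\label{coer}
H(p,y)\ge\Lambda^{-1}|p|^q-\Lambda
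\end{equation}
and
\begin{equation}\label{star}
p\cdot D_pH(p,y)\ge H(p,y).
\end{equation}
Condition \eqref{star} says that $t\mapsto H(tp,y)/t$ is nondecreasing. Hence
\begin{equation}\label{star2}
H(tp,y)\le tH(p,y)\qquad\text{for }0\le t\le1 .
\end{equation}
These hypotheses are in force throughout the paper.

For $\delta>0$ let $v^\delta=v^\delta(\cdot\,;p)$ be the bounded solution of the \emph{approximate cell problem}
\begin{equation}\label{acp}
\delta v^\delta-\Delta v^\delta+H(p+Dv^\delta,y)=0\quad\text{in }\Rd .
\end{equation}
We call $p$ \emph{ballistic} if $\limsup_{\delta\to0}(-\delta v^\delta(0;p))>0$ with positive probability. This definition does not presuppose homogenization. If $H\ge0$ then $-\delta v^\delta\ge0$, and the slopes which are not ballistic are exactly those of the flat spot $\{\Hb=0\}$. For general $H$ we make no claim at levels $\Hb(p)\le0$.

\subsection{The main results}
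For $\mu>0$ and a unit vector $e$, put $U:=\{y:y\cdot e>0\}$. Let $m=m_{\mu,e}$ be the nonnegative Lipschitz solution of the metric problem
\begin{equation}\label{mp}
-\Delta m+H(Dm,y)=\mu\quad\text{in }U,\qquad m=0\quad\text{on }\partial U .
\end{equation}
Our first result bounds all of its increments, at any distance from the boundary.

\begin{thm}[Increments of the metric problem]\label{T1}
There is a number $s=s(\mu,e)>0$ such that, for all $x,x'\in\overline U$,
\begin{equation}\label{inc}
\big\|m(x)-m(x')-s\,e\cdot(x-x')\big\|_*\le C|x-x'|^{1/2}.
\end{equation}
\end{thm}

Sending the boundary to infinity gives correctors.

\begin{thm}[Exact correctors]\label{T2}
The ballistic slopes are exactly the vectors $s(\mu,e)e$ with $\mu>0$ and $|e|=1$. If $p=s(\mu,e)e$, then $-\delta v^\delta(0;p)\to\Hb(p):=\mu$ almost surely. Moreover, on an extension of the probability space there is a random Lipschitz function $w\in C^2(\Rd)$, with $w(0)=0$, such that:
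\begin{enumerate}
\item[(i)] $w$ solves \eqref{cell} almost surely;
\item[(ii)] the pair $(\Xi,Dw)$ is stationary;
\item[(iii)] for all $R,\lambda>0$,
\[
\Prob\Big[\sup_{B_R}|w|>\lambda R^{1/2}\Big]\le C\exp(-c\lambda^2).
\]
\end{enumerate}
In particular, for almost every $\Xi$, equation \eqref{cell} has a solution with $|w(y)|\le C(|y|\log\log|y|)^{1/2}$ for all large $|y|$.
\end{thm}

The correctors yield error estimates with no logarithms, no polynomial prefactor and no restriction on the size of the deviation.

\begin{thm}[Error estimates]\label{T3}
Let $p$ be ballistic and $\lambda>0$.
\begin{enumerate}
\item[(i)] For every $0<\delta\le1$,
\[
\Prob\big[\,|\delta v^\delta(0;p)+\Hb(p)|>\lambda\big]\le C\exp\Big(-\frac{c\lambda^2}{\delta}\Big).
\]
\item[(ii)] Let $u^\ep$ solve \eqref{HJ} with $u^\ep(x,0)=p\cdot x$ and with $u^\ep-p\cdot x$ bounded for bounded times. For all $x\in\Rd$ and $t\ge\ep$,
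\[
\Prob\big[\,|u^\ep(x,t)-p\cdot x+t\Hb(p)|>\lambda\big]\le C\exp\Big(-\frac{c\lambda^2}{\ep t}\Big).
\]
\end{enumerate}
\end{thm}

\subsection{Examples}
In each example the coefficients are local averages of smooth bounded functions of $\Xi$ with bounded derivatives. The main example is
\[
H_1(p,y)=a\Big(\frac p{|p|},y\Big)|p|^q-V(y),\qquad a\ge c>0,\quad V\ge0 .
\]
The smooth dependence of $a$ on the direction is arbitrary. If $V=0$, comparison with linear functions gives $s(\mu,e)\le C\mu^{1/q}$, and every $p\ne0$ is ballistic.

Every convex Hamiltonian with $H(0,y)\le0$ satisfies \eqref{star}. This includes
\[
H_2(p,y)=\tfrac12|p|^2+\beta(y)\cdot p-V(y),\qquad V\ge0,
\]
with an arbitrary drift $\beta$ of the above form.

Finally, suppose that \eqref{star} is dropped but $H-p\cdot D_pH\le\mu_0$ for some constant $\mu_0$. The theorems then apply to $H-\mu_0$, and give correctors for all sufficiently large $|p|$. This covers $|p|^q$ plus any perturbation of the form \eqref{form} which vanishes for large $|p|$.

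\section{Preliminaries}\label{Pre}

The first two subsections are deterministic. In them $\Xi$ is any continuous field.

\subsection{The metric problem: basic properties}
We begin with a comparison principle which allows the boundary data to grow. Arguments of this kind appear in \cite{AC2}.

\begin{lem}\label{comp}
Let $U'$ be a half-space and $u,u'\in C^2(U')\cap C(\overline{U'})$. Suppose that $|Du|\le K'$, that $u'$ is bounded below, and that
\[
-\Delta u+H(Du,y)\le\mu\le-\Delta u'+H(Du',y)\quad\text{in }U'.
\]
There is $c_0>0$, depending also on $K'$, such that, for all $\eta\in(0,1)$ and $x_0\in\Rd$, the function
\[
(1-\eta)u-u'-c_0\eta\langle\,\cdot-x_0\rangle
\]
is bounded in $U'$ by its supremum over $\partial U'$. In particular, if $u=u'=0$ on $\partial U'$, then $u\le u'$.
\end{lem}

\begin{proof}
Fix $x\in U'$. Choose a nondecreasing $C^1$ function $\vartheta:\R\to[\eta,1]$ which equals $\eta$ on $(-\infty,u(x)]$, equals $1$ near $+\infty$, and satisfies $\vartheta'\le\mu\vartheta/(2K'^2)$. Define $\phi$ by $\phi'=1-\vartheta$ and $\phi(r)=(1-\eta)r$ for $r\le u(x)$. Then $\phi$ is bounded above and $\phi(r)\le(1-\eta)r$ for all $r$. By \eqref{star2},
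\[
-\Delta\phi(u)+H(D\phi(u),y)\le(1-\vartheta(u))\mu+\vartheta'(u)K'^2\le\mu-\tfrac12\eta\mu .
\]
By \eqref{growth}, $\tilde u:=\phi(u)-c_0\eta\langle\,\cdot-x_0\rangle$ is a strict subsolution at level $\mu$ if $c_0$ is small. The function $\tilde u-u'$ tends to $-\infty$ at infinity and has no interior maximum. Hence $(\tilde u-u')(x)\le\sup_{\partial U'}(\tilde u-u')$, which gives the first claim. For the second, let $\eta\to0$.
\end{proof}

\begin{prop}\label{exist}
Problem \eqref{mp} has a unique nonnegative Lipschitz solution $m\in C^2(U)$. There is a constant $K\le C$, independent of $\Xi$ and $e$, such that
\[
|Dm|\le K,\qquad c\,y\cdot e\le m(y)\le K\,y\cdot e .
\]
The solution depends continuously on $\Xi$ in the locally uniform topologies. If $0<\mu<\mu'$, then
\begin{equation}\label{mono}
m_{\mu,e}\le m_{\mu',e}\le\frac{\mu'}{\mu}\,m_{\mu,e}.
\end{equation}
\end{prop}

\begin{proof}
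Existence and the bounds are recalled in the appendix. Uniqueness follows from Lemma \ref{comp}, and continuity from uniqueness and local compactness. By \eqref{star2}, $(\mu/\mu')m_{\mu',e}$ is a subsolution at level $\mu$. So \eqref{mono} also follows from Lemma \ref{comp}.
\end{proof}

\subsection{The linearized equation}
Set
\[
L:=-\Delta+b\cdot D,\qquad b(y):=D_pH(Dm(y),y),
\]
so that $|b|\le C$. The main use of \eqref{star} is that it makes $m$ a Lyapunov function:
\begin{equation}\label{lyap}
Lm\ge-\Delta m+H(Dm,y)=\mu .
\end{equation}
With $\gamma:=\mu/(2K^2)$, $\kappa:=\gamma\mu/2$ and $\psi:=e^{\gamma m}$, it follows that
\begin{equation}\label{psi}
L\psi\ge\kappa\psi,\qquad|D\log\psi|\le C .
\end{equation}

Let $X$ be the diffusion $dX_t=-b(X_t)\,dt+\sqrt2\,dB_t$, stopped at the time $\tau$ at which it leaves $U$. We write $E_x$ for the expectation when $X_0=x$, the medium being fixed. The Green function $G(x,\cdot)$ is the density of the expected occupation measure of $X$ before $\tau$. It\^o's formula, \eqref{lyap} and \eqref{psi} give
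\begin{equation}\label{ito}
E_x\tau\le\frac{m(x)}\mu,\qquad E_x\int_0^\tau\psi(X_t)\,dt\le\frac{\psi(x)}\kappa,\qquad E_x[\psi(X_t);\,t<\tau]\le e^{-\kappa t}\psi(x).
\end{equation}
Now apply the strong Markov property at the first entrance into a unit ball, or into a strip along $\partial U$. Since $\psi$ varies by a bounded factor on a unit ball, we obtain, for all $x,a\in U$,
\begin{equation}\label{loc}
\int_{B_1(a)\cap U}G(x,y)\,dy\le C,\qquad\int_{\{0<y\cdot e<2\}}G(x,y)\,dy\le C .
\end{equation}

Next we differentiate $m$ with respect to the noise. Let $\hh:=L^2(\Rd;\R^N)$, with inner product $\langle\cdot,\cdot\rangle$. For $a\in U$ define $k_a\in\hh$ by
\[
k_a(z):=\int_{\Rd}D_\xi F\big(Dm(a),z'-a,\Xi(z')\big)\rho(z'-z)\,dz' .
\]
The function $k_a$ is smooth and supported in $B_{1/2}(a)$, and $|k_a|+|Dk_a|\le C$.

\begin{lem}\label{deriv}
Let $h\in C_c^\infty(\Rd;\R^N)$, and let $m_\eta$ be the solution of \eqref{mp} for the field $\Xi+\eta\,\rho*h$. Then $|m_\eta-m|\le C_h|\eta|m$ for $|\eta|\le1$, and
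\begin{equation}\label{Dm}
\lim_{\eta\to0}\frac{m_\eta(x)-m(x)}\eta=\langle\MD m(x),h\rangle,\qquad\text{where}\quad\MD m(x):=-\int_UG(x,a)\,k_a\,da .
\end{equation}
Moreover,
\begin{equation}\label{Dmbound}
\|\MD m(x)\|_{H^1(\Rd)}^2\le C\,x\cdot e .
\end{equation}
\end{lem}

\begin{proof}
The perturbed Hamiltonian $H_\eta$ differs from $H$ by at most $C_h|\eta|$ on $\{|p|\le K\}$. So each of $m,m_\eta$ is a subsolution of the other's equation at level $\mu+C_h|\eta|$. Rescaling as in the proof of \eqref{mono} gives the first claim. Interior estimates then show that $Dm_\eta\to Dm$ locally uniformly.

The quotient $\zeta_\eta:=(m_\eta-m)/\eta$ satisfies
\[
-\Delta\zeta_\eta+b_\eta\cdot D\zeta_\eta=-\eta^{-1}(H_\eta-H)(Dm_\eta,y),
\]
where $b_\eta$ is the average of $D_pH(\cdot,y)$ over the segment from $Dm$ to $Dm_\eta$. Locally uniformly, $b_\eta\to b$ and the right side tends to $-\langle k_y,h\rangle$. Any limit point $\zeta$ of $\zeta_\eta$ thus lies in $W^{2,r}_{\rm loc}(U)$ for all $r<\infty$, and satisfies $L\zeta=-\langle k_y,h\rangle$ and $|\zeta|\le C_hm$. By It\^o's formula,
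\[
\zeta(x)=-E_x\int_0^{t\wedge\tau}\langle k_{X_r},h\rangle\,dr+E_x[\zeta(X_t);\,t<\tau].
\]
The last term tends to $0$ as $t\to\infty$, by \eqref{ito} and $m\le\psi/\gamma$. This proves \eqref{Dm}.

Finally, $k_a$ and $k_{a'}$ have disjoint supports if $|a-a'|>1$. By \eqref{loc} and \eqref{ito},
\[
\|\MD m(x)\|_{H^1}^2\le C\iint_{|a-a'|\le1}G(x,a)G(x,a')\,da\,da'\le CE_x\tau\le C\,x\cdot e.\qedhere
\]
\end{proof}

\subsection{Other preliminary results}
We use the following standard facts about the Gaussian Sobolev space $\mathbb D^{1,2}$ and the Malliavin derivative $\MD$; see \cite{Bo,N}. For $h\in\hh$ let $\mathcal E(h):=\exp(W(h)-\frac12\|h\|^2)$.
\begin{enumerate}
\item[(a)] We have $\MD\mathcal E(h)=h\,\mathcal E(h)$. The span of the $\mathcal E(h)$ with $h\in C_c^\infty$ is dense in $\mathbb D^{1,2}$.
\item[(b)] If $Z\in\mathbb D^{1,2}$, then $h\mapsto\E[Z\mathcal E(h)]$ is differentiable on $\hh$, with gradient $\E[\mathcal E(h)\MD Z]$.
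\item[(c)] Let $Z\in L^2$ and $Y\in L^2(\Prob;\hh)$. If $\eta^{-1}(Z(W+\eta h)-Z(W))\to\langle Y,h\rangle$ boundedly for every $h\in C_c^\infty$, then $Z\in\mathbb D^{1,2}$ and $\MD Z=Y$.
\item[(d)] If $Z\in\mathbb D^{1,2}$ and $\|\MD Z\|_\hh\le\sigma$ almost surely, then $\|Z-\E Z\|_*\le C\sigma$.
\end{enumerate}
By (c) and Lemma \ref{deriv}, $m(x)\in\mathbb D^{1,2}$, and its Malliavin derivative is given by \eqref{Dm}.

\begin{lem}\label{chain}
Let $Z$ be a continuous random field on an affine subspace $P\subseteq\Rd$, with $Z(y_0)=0$ and $\|Z(x)-Z(y)\|_*\le C|x-y|^{1/2}$. Then, for all $R,\eta,t>0$,
\[
\Big\|\sup_{P\cap B_R(y_0)}|Z|\Big\|_*\le CR^{1/2},\qquad
\Prob\Big[\sup_{y\in P}\big(|Z(y)|-\eta|y-y_0|\big)>\eta t\Big]\le C\exp(-c\eta^2t).
\]
\end{lem}

\begin{proof}
The first bound is Dudley's entropy inequality in its tail form \cite[Section 8.1]{V}. The event in the second implies that $|Z|>\eta2^{j-1}t$ somewhere in $B_{2^jt}(y_0)$, for some $j\ge0$. Its probability is therefore at most $\sum_{j\ge0}C\exp(-c\eta^22^jt)$. This suffices if $\eta^2t\ge1$, and otherwise the claim is trivial.
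\end{proof}

\section{Estimating the minors of the Green function}\label{Min}

This section is deterministic. It uses only the bounds on $b$ and $Dm$, the boundary condition for $m$, and \eqref{lyap}. For $x,x'\in U$ define
\[
M(a,a'):=G(x,a)G(x',a')-G(x,a')G(x',a).
\]
Near the diagonal, each of the two products can have mass of order $x\cdot e$. Their difference cannot.

\begin{prop}\label{minor}
For all $x,x'\in U$,
\begin{equation}\label{minoreq}
\iint_{\{a,a'\in U:\ |a-a'|\le1\}}|M(a,a')|\,da\,da'\le C .
\end{equation}
\end{prop}

The idea is to attach to $X$ a Poisson clock of rate $2^n\psi(X_t)$ and record the position of its last ring. This typically lies near the layer where $2^n\psi\approx1$, and its density there is comparable to the full Green function, backtracking included. As $n$ increases the layer moves toward $\partial U$, and the position of the last ring evolves by a Markov kernel which does not depend on the starting point.

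\begin{proof}
For $n\in\Z$ set $r_n:=2^n\psi$ and
\[
q_n(y):=E_y\exp\Big(-\int_0^\tau r_n(X_t)\,dt\Big).
\]
Let $G_n$ be the Green function of $X$ with additional killing at rate $r_n$. Jensen's inequality and \eqref{ito} give
\begin{equation}\label{qlow}
\exp(-r_n/\kappa)\le q_n\le1 .
\end{equation}

\emph{Step 1.} We derive the evolution of the last ring. The Markov property and the fundamental theorem of calculus, applied to the exponential weights, give
\begin{align}
1-q_n(y)&=\int G(y,a)\,r_n(a)q_n(a)\,da,\label{id1}\\
q_n(y)-q_{n+1}(y)&=\int G_n(y,a)\,r_n(a)q_{n+1}(a)\,da,\label{id2}\\
G(y,a')&=G_n(y,a')+\int G(y,a)\,r_n(a)\,G_n(a,a')\,da .\label{id3}
\end{align}
In \eqref{id2} we used $r_{n+1}-r_n=r_n$. Define
\[
f_n:=G(x,\cdot)\,r_nq_n,\qquad\sigma_n:=G_n(x,\cdot)\,r_nq_{n+1},
\]
and define $f_n',\sigma_n'$ in the same way from $x'$. By \eqref{id1}, $f_n$ has mass at most one. By \eqref{id2}, $\sigma_n$ has mass $q_n(x)-q_{n+1}(x)$, so the masses of the $\sigma_n$ sum to at most one. The same holds for $f_n'$ and $\sigma_n'$. By \eqref{id2} again,
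\[
T_n(a,da'):=\frac{q_{n+1}(a)\,\delta_a(da')+G_n(a,a')\,r_n(a')q_{n+1}(a')\,da'}{q_n(a)}
\]
is a probability kernel. Write $f_{n+1}$ as the sum of two copies of $G(x,\cdot)r_nq_{n+1}$, and insert \eqref{id3} in one of them. This gives
\begin{equation}\label{evol}
f_{n+1}=f_nT_n+\sigma_n,\qquad f_{n+1}'=f_n'T_n+\sigma_n' .
\end{equation}

\emph{Step 2.} We show that nearby points can be coupled. Let
\[
S_n:=\{(a,a'):\ a\cdot e\ge2,\quad1\le r_n(a)<2,\quad|a-a'|\le1\},
\]
and fix $(a,a')\in S_n$. By \eqref{psi} and \eqref{qlow}, the functions $r_n,q_n,q_{n+1}$ lie between $c$ and $C$ on $B_2(a)\subseteq U$.

Since $|b|\le C$, the transition density of $X$ killed on leaving $B_2(a)$ is at least $c$ on $\overline B_1(a)\times\overline B_1(a)$, for times in $[1,2]$. This is Aronson's lower bound \cite{Ar}. Hence $G_n(a,\cdot)\ge c$ and $G_n(a',\cdot)\ge c$ on $B_1(a)$. So $T_n(a,\cdot)$ and $T_n(a',\cdot)$ both dominate a measure $\pi$ of mass $\alpha$, where $\alpha\ge c$ is independent of $n,a,a'$.

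For finite measures write $f\wedge g:=f\otimes g-g\otimes f$, and let $\|\cdot\|$ be the total variation norm. The part $\pi\otimes\pi$ cancels in $T_n(a,\cdot)\wedge T_n(a',\cdot)$. Therefore
\begin{equation}\label{couple}
\tfrac12\big\|T_n(a,\cdot)\wedge T_n(a',\cdot)\big\|\le1-\alpha^2\mathbf 1_{S_n}(a,a')\qquad\text{for all }a,a'\in U.
\end{equation}

\emph{Step 3.} We sum the resulting dissipation. The measure $\nu_n:=f_n\wedge f_n'$ has $\|\nu_n\|\le2$, and its density is
\begin{equation}\label{nu}
\nu_n(a,a')=M(a,a')\,r_n(a)q_n(a)\,r_n(a')q_n(a').
\end{equation}
By antisymmetry,
\[
(f_nT_n)\wedge(f_n'T_n)=\frac12\iint\nu_n(a,a')\;T_n(a,\cdot)\wedge T_n(a',\cdot)\,da\,da' .
\]
Combining this with \eqref{evol} and \eqref{couple}, we find
\[
\|\nu_{n+1}\|\le\|\nu_n\|-\alpha^2\iint_{S_n}|\nu_n|+2\|\sigma_n\|+2\|\sigma_n'\| .
\]
Summing over $n$ gives $\alpha^2\sum_{n\in\Z}\iint_{S_n}|\nu_n|\le6$. By \eqref{nu} and Step 2, $|\nu_n|\ge c|M|$ on $S_n$. The sets $S_n$ partition $\{a\cdot e\ge2,\ |a-a'|\le1\}$, so this part of \eqref{minoreq} is at most $C$.

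On the remaining part, where $a\cdot e<2$, no cancellation is needed. By \eqref{loc}, each of the two products in $M$ has integral at most $C$ there.
\end{proof}

\section{Estimating the increments of the metric problem}\label{Inc}

We prove Theorem \ref{T1}, first for increments parallel to $\partial U$ and then in the normal direction.

\subsection{Increments parallel to the boundary}
Fix a unit vector $\theta\perp e$. In the next lemma, $\partial_\theta\MD m(x)$ denotes the derivative of the function $z\mapsto\MD m(x)(z)$.

\begin{lem}\label{ibp}
Identity \eqref{ibpintro} holds for every $x\in U$ and $\Phi\in\mathbb D^{1,2}$.
\end{lem}

\begin{proof}
We know that $|\partial_\theta m|\le K$, and $\partial_\theta\MD m(x)$ is bounded in $\hh$ by \eqref{Dmbound}. So both sides are continuous in $\Phi\in\mathbb D^{1,2}$, and by (a) we may take $\Phi=\mathcal E(h)$ with $h\in C_c^\infty$.

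Translation by $t\theta$ preserves $U$ and the law of $W$. By uniqueness for \eqref{mp},
\[
\E\big[m(x+t\theta)\,\mathcal E(h)\big]=\E\big[m(x)\,\mathcal E(h(\cdot+t\theta))\big].
\]
Differentiate at $t=0$ using (b), and integrate by parts in $z$:
\[
\E\big[\partial_\theta m(x)\,\mathcal E(h)\big]=\E\big[\mathcal E(h)\langle\MD m(x),\partial_\theta h\rangle\big]=-\E\big\langle\partial_\theta\MD m(x),h\,\mathcal E(h)\big\rangle.\qedhere
\]
\end{proof}

\begin{prop}\label{trans}
For all $x\in\overline U$ and $r>0$, we have $\|m(x+r\theta)-m(x)\|_*\le Cr^{1/2}$.
\end{prop}

\begin{proof}
We may assume that $x\in U$. For $y,y'\in U$ let
\[
\Gamma(y,y'):=\langle\partial_\theta\MD m(y),\MD m(y')\rangle=\iint G(y,a)G(y',a')\,A(a,a')\,da\,da',
\]
where $A(a,a'):=\langle\partial_\theta k_a,k_{a'}\rangle$. The kernel $A$ is bounded and vanishes for $|a-a'|>1$. An integration by parts shows that $A(a',a)=-A(a,a')$. Thus $\Gamma(y,y')=\frac12\iint MA$, where $M$ is the minor for the points $y,y'$. Proposition \ref{minor} gives the deterministic bound
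\begin{equation}\label{Gamma}
|\Gamma(y,y')|\le C\qquad\text{for all }y,y'\in U .
\end{equation}

Put $Z:=m(x+r\theta)-m(x)$, which is bounded, and $\varphi(\lambda):=\E e^{\lambda Z}$ for $\lambda\in\R$. Lemma \ref{ibp} with $\Phi=e^{\lambda Z}$ yields
\begin{align*}
\varphi'(\lambda)&=\int_0^r\E\big[\partial_\theta m(x+t\theta)\,e^{\lambda Z}\big]\,dt\\
&=-\lambda\int_0^r\E\Big[e^{\lambda Z}\big(\Gamma(x+t\theta,x+r\theta)-\Gamma(x+t\theta,x)\big)\Big]\,dt .
\end{align*}
By \eqref{Gamma}, $|\varphi'(\lambda)|\le Cr|\lambda|\varphi(\lambda)$. Hence $\varphi(\lambda)\le\exp(Cr\lambda^2)$ for all $\lambda\in\R$, which is the claim.
\end{proof}

\subsection{Increments normal to the boundary}
Proposition \ref{trans} says that $m$ is nearly constant on each plane parallel to $\partial U$. We use this to restart the metric problem from such a plane.

\begin{lem}\label{restart}
Let $x_0\in\overline U$ and $U':=x_0+U$. Let $m'$ solve \eqref{mp} with $U'$ in place of $U$. For every $t\ge1$,
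\[
\big\|m(x_0+te)-m(x_0)-m'(x_0+te)\big\|_*\le Ct^{1/2}.
\]
\end{lem}

\begin{proof}
Put $u:=m-m(x_0)$ and $x:=x_0+te$. Both $u$ and $m'$ are $K$-Lipschitz solutions in $U'$ and are bounded below. Let $\eta\in(0,1)$, and apply Lemma \ref{comp} to the pair in both orders. Since $|u(x)|,|m'(x)|\le Kt$, we obtain
\[
|u(x)-m'(x)|\le C\eta t+\sup_{y\in\partial U'}\big(|u(y)|-c_0\eta|y-x_0|\big).
\]
By Proposition \ref{trans}, Lemma \ref{chain} applies to $u$ on $\partial U'$. It gives
\[
\Prob\big[\,|u(x)-m'(x)|>C\eta t\big]\le C\exp(-c\eta^2t)\qquad\text{for all }0<\eta<1 .
\]
As $|u(x)-m'(x)|\le2Kt$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\overline m(t):=\E m(te)$. By stationarity $\E m(y)=\overline m(y\cdot e)$, and $m'(x_0+te)$ has the law of $m(te)$. Taking expectations in Lemma \ref{restart} gives
\[
|\overline m(\ell+t)-\overline m(\ell)-\overline m(t)|\le Ct^{1/2}\qquad\text{for }\ell\ge0,\ t\ge1 .
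\]
Hence $|\overline m(nt)-n\overline m(t)|\le Cnt^{1/2}$ for every integer $n\ge1$. Since $\overline m$ is Lipschitz, every limit point of $\overline m(T)/T$ as $T\to\infty$ lies within $Ct^{-1/2}$ of $\overline m(t)/t$. So $s:=\lim_{T\to\infty}\overline m(T)/T$ exists, lies in $[c,K]$, and satisfies
\[
|\overline m(t)-st|\le Ct^{1/2}.
\]
By (d) and \eqref{Dmbound}, we also have $\|m(te)-\overline m(t)\|_*\le Ct^{1/2}$. These two bounds and Lemma \ref{restart} give
\[
\|m(x_0+te)-m(x_0)-st\|_*\le Ct^{1/2}
\]
for all $x_0\in\overline U$ and $t\ge1$. For $t\le1$ the same bound follows from $|Dm|\le K$. A general increment is the sum of a normal and a parallel one, so Proposition \ref{trans} completes the proof.
\end{proof}

\section{Correctors and error estimates}\label{Cor}

\subsection{Construction of the corrector}
Fix $\mu$ and $e$, and let $p:=s(\mu,e)e$. Extend $m$ by zero outside $U$. For $\ell>0$ define
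\[
\Xi_\ell:=\Xi(\cdot+\ell e),\qquad w_\ell(y):=m(y+\ell e)-m(\ell e)-p\cdot y .
\]
Let $Q_n$ be the average over $\ell\in[n,2n]$ of the law of $(\Xi_\ell,w_\ell)$, in the locally uniform topology. The first marginal is always the law of $\Xi$. The functions $w_\ell$ are $2K$-Lipschitz and vanish at $0$. So the $Q_n$ are tight, and we let $(\Xi,w)$ have the law of a limit point $Q$. Disintegrating $Q$ over its first marginal realizes $w$ on an extension of the original probability space.

For $z\in\Rd$ consider the shift
\[
(\Xi,w)\longmapsto\big(\Xi(\cdot+z),\,w(\cdot+z)-w(z)\big).
\]
If $z\perp e$, it preserves each $Q_n$. If $z=te$, it replaces $\ell$ by $\ell+t$, and so changes $Q_n$ by at most $2|t|/n$ in total variation. Thus $Q$ is invariant under all shifts, which is (ii).

The function $w_\ell$ solves $-\Delta w_\ell+H(p+Dw_\ell,y)=\mu$ in $\{y\cdot e>-\ell\}$, for the field $\Xi_\ell$. Its Laplacian is bounded there, so its gradient is locally equicontinuous. Using Skorokhod's representation we pass to the limit, and find that almost surely
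\begin{equation}\label{weq}
-\Delta w+H(p+Dw,y)=\mu\quad\text{in }\Rd .
\end{equation}
Schauder estimates give $w\in C^2$.

The bound \eqref{inc} also passes to the limit, and gives $\|w(x)-w(y)\|_*\le C|x-y|^{1/2}$. Lemma \ref{chain} yields (iii). The Borel-Cantelli lemma along $R=2^j$ then gives $|w(y)|\le C(|y|\log\log|y|)^{1/2}$ for large $|y|$, almost surely. In particular, for every $\eta>0$, the random variable
\[
Y_\eta:=\sup_{y\in\Rd}\big(|w(y)|-\eta|y|\big)
\]
is finite and nonnegative. Lemma \ref{chain} shows that
\begin{equation}\label{Y}
\Prob[Y_\eta>\eta t]\le C\exp(-c\eta^2t)\qquad\text{for all }t>0 .
\end{equation}

\subsection{The approximate cell problem and the time-dependent problem}
We keep $p=s(\mu,e)e$ and let $0<\eta,\delta\le1$. By \eqref{growth} and \eqref{weq}, the functions $w\pm\eta\langle y\rangle$ solve \eqref{weq} up to an error of at most $C\eta$.

The function $v^\delta-w-\eta\langle y\rangle$ attains its maximum at some point $y_0$. There, \eqref{acp} gives $\delta v^\delta(y_0)\le-\mu+C\eta$. Comparing the values at $0$ and $y_0$ gives $v^\delta(0)\le v^\delta(y_0)+\eta+Y_\eta$. The same argument at a minimum of $v^\delta-w+\eta\langle y\rangle$ gives the reverse bounds, so that
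\begin{equation}\label{vd}
|\delta v^\delta(0;p)+\mu|\le C\eta+\delta Y_\eta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\delta\to0$ and then $\eta\to0$ in \eqref{vd}. This shows that $-\delta v^\delta(0;p)\to\mu$ almost surely. So $p=s(\mu,e)e$ is ballistic and $\Hb(p)=\mu$, and the function $w$ has all the stated properties.

It remains to show that there are no other ballistic slopes. Let $p'=te$ with $0\le t\le s(\mu,e)$, and put $\beta:=t/s(\mu,e)$. By \eqref{star2},
\[
-\Delta(\beta w)+H\big(p'+D(\beta w),y\big)\le\beta\mu\le\mu .
\]
The argument for \eqref{vd}, at a minimum of $v^\delta(\cdot\,;p')-\beta w+\eta\langle y\rangle$, shows that
\[
\limsup_{\delta\to0}\big(-\delta v^\delta(0;p')\big)\le\mu\quad\text{almost surely}.
\]
Therefore, if $te$ is ballistic, then $t>s(\mu,e)$ for some $\mu>0$.

By \eqref{mono}, $\mu\mapsto s(\mu,e)$ is continuous. It tends to infinity with $\mu$, because $r\,y\cdot e$ is a subsolution of \eqref{mp} as soon as $\mu\ge C(1+r)^q$. Hence $t=s(\mu,e)$ for some $\mu>0$.
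\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Write $p=s(\mu,e)e$. The functions $v^\delta$ and $u^\ep$ depend only on $\Xi$, so we may work on the extended probability space. By \eqref{vd} and \eqref{Y} with $t=1/\delta$,
\[
\Prob\big[\,|\delta v^\delta(0;p)+\mu|>C\eta\big]\le C\exp(-c\eta^2/\delta)\qquad\text{for }0<\eta\le1 .
\]
Since $|\delta v^\delta|\le C$ by the maximum principle, this gives (i).

For (ii), scaling and stationarity reduce us to $\ep=1$, $x=0$ and $t\ge1$. For a suitable $C$, the functions
\[
p\cdot y+w(y)-\mu t\pm\big(\eta\langle y\rangle+Y_\eta+C\eta t\big)
\]
are a strict supersolution and a strict subsolution of \eqref{HJ}. They enclose $u^1$ at time zero and, because $w$ is sublinear, for large $|y|$ on bounded time intervals. The maximum principle gives
\[
|u^1(0,t)+\mu t|\le C\eta t+Y_\eta .
\]
Together with \eqref{Y} and the deterministic bound $|u^1(0,t)|\le Ct$, this proves (ii).
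\end{proof}

\appendix
\section{Solvability and gradient bounds}

We complete the proof of Proposition \ref{exist}. By \eqref{growth} and \eqref{star2}, the function $c\,y\cdot e$ is a subsolution of \eqref{mp}. By \eqref{coer}, $C\,y\cdot e$ is a supersolution. Since $H$ grows at most quadratically, we may use two classical results.
\begin{itemize}
\item On a smooth bounded domain there is a solution between an ordered subsolution and supersolution \cite{AmC}.
\item A bounded function with $|\Delta u|\le C(1+|Du|^2)$ satisfies interior $C^{1,\alpha}$ estimates depending only on $C$, $\sup|u|$ and the dimension \cite[Chapter 4]{LU}.
\end{itemize}
Exhausting $U$ by bounded domains, we obtain a solution $m$ between the two barriers. It is of class $C^3$ in $U$, because $H$ is locally $C^{1,\alpha}$. The same construction with constant barriers produces $v^\delta$, which is unique by the maximum principle.

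It remains to bound $Dm$. If $r:=y\cdot e\le2$, we apply the interior estimate to the bounded function $r^{-1}m(y+r\,\cdot)$ on $B_1$, and get $|Dm(y)|\le C$.

If $y\cdot e>2$, we use Bernstein's method. The function $g:=\frac12|Dm|^2$ satisfies
\[
-\Delta g+b\cdot Dg=-|D^2m|^2-D_yH\cdot Dm\le C-cg^q,\qquad|b|\le C(1+g)^{(q-1)/2}.
\]
Here we used $d\,|D^2m|^2\ge(H-\mu)^2$, the bounds \eqref{growth} and \eqref{coer}, and $2q>q+1$. Let $\chi$ be a smooth cutoff supported in $B_1(y)$, with $0\le\chi\le1$ and $\chi(y)=1$. At a positive maximum of $\chi^{2/(q-1)}g$ we have $|Dg|\le Cg/\chi$ and $\Delta g\le Cg/\chi^2$. Hence, at that point,
\[
cg^q\le C+Cg\chi^{-2}+Cg(1+g)^{(q-1)/2}\chi^{-1}.
\]
This forces $\chi^2g^{q-1}\le C$ there, and so $|Dm(y)|\le C$.

\end{document}
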